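\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Set}[1]{\mathcal{#1}}
\newcommand{\near}[1]{\langle #1\rangle}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\St}{St}

\title{Flats of every dimension in subgroups of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F65, 20F67}
\keywords{Flat closing, cube complex, relative hyperbolicity, height}

\begin{document}

\begin{abstract}
For every $n\ge 2$ we construct a compact nonpositively curved cube complex of dimension $n$ whose universal cover contains an $n$--flat and whose fundamental group $G$ embeds in a word-hyperbolic group. Thus no flat, however large its dimension, forces a $\CAT(0)$ group to contain $\Z^2$, even when the group is cocompactly cubulated.

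The group $G$ is hyperbolic relative to a rescaled copy of itself. It follows that every nontrivial element of $G$ is Morse. As an application, we find a hyperplane stabilizer of infinite height such that no nontrivial element lies in infinitely many of its conjugates.
\end{abstract}

\maketitle

\section{Introduction}

The conjugates of a quasiconvex subgroup of a word-hyperbolic group can overlap only in limited ways: Gitik--Mitra--Rips--Sageev showed that such a subgroup has finite height and width \cite{GMRS}. Hruska--Wise proved versions of these statements for relatively hyperbolic groups \cite{HW}. Their theorems confine any failure of finiteness to the peripheral subgroups.

When a group acts geometrically on a $\CAT(0)$ cube complex, such a failure has a visible geometric cause. A flat subcomplex of dimension at least two forces some hyperplane stabilizer to have infinite height. In the familiar examples there is an algebraic cause as well, and by passing to peripheral subgroups one eventually finds commuting elements. In this paper we build groups for which the passage to peripheral subgroups never ends. Their cube complexes contain flats of any prescribed dimension, while their abelian subgroups are all cyclic.

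\subsection{Flats and abelian subgroups}

Let $G$ act geometrically on a proper $\CAT(0)$ space. The \emph{geometric rank} is the largest dimension of a flat in the space, and the \emph{algebraic rank} is the largest rank of a free abelian subgroup of $G$. By the Flat Torus Theorem \cite{BH}, the algebraic rank is at most the geometric rank. Gromov's flat closing problem \cite[6.B$_3$]{Gromov} asks about the converse.

The two ranks agree for real analytic manifolds \cite{BS}, for Coxeter groups \cite{CH}, and for spaces with isolated flats \cite{HK}. For cube complexes, Sageev--Wise obtained periodic flats under a hypothesis on facing triples of hyperplanes \cite{SW}, while the examples of Kari--Papasoglu \cite{KP} and Wise \cite{Wise} pointed in the other direction. Italiano--Martelli--Migliorini found a nonhyperbolic subgroup of finite type in a hyperbolic group \cite{IMM}. Building on this, Martelli answered Gromov's question by constructing a $4$--dimensional compact locally $\CAT(0)$ space whose fundamental group is a nonhyperbolic subgroup of a hyperbolic group \cite{Martelli}.

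Martelli's example comes from one particular fibered hyperbolic $5$--manifold. Taking products increases the geometric rank, but it creates $\Z^2$ subgroups. So one could still hope that a flat of sufficiently high dimension forces two independent elements to commute. Our main result is that no dimension suffices.

\begin{thm}\label{thm:Main}
For each $n\ge 2$ there is a compact, connected, nonpositively curved cube complex $X$ of dimension $n$ such that $\widetilde X$ contains an $n$--flat and $\pi_1X$ embeds in a torsion-free word-hyperbolic group. In particular, every abelian subgroup of $\pi_1X$ is cyclic.
\end{thm}

Multiplying by tori, we see that the Flat Torus Theorem gives the only relation between the two ranks when both are positive.

\begin{cor}
Whenever $1\le k\le n$, there is a compact nonpositively curved cube complex of dimension $n$ with geometric rank $n$ and algebraic rank $k$. \qed
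\end{cor}

\subsection{Groups that are hyperbolic relative to themselves}

Let $X^{[M]}$ denote the cube complex obtained from $X$ by cutting each $k$--cube into $M^k$ cubes. A \emph{hyperbolic self-similarity} of a compact, connected, nonpositively curved cube complex $X$ is a combinatorial local isometry $\sigma\colon X^{[M]}\to X$, with $M\ge 2$, such that $\pi_1X$ is hyperbolic relative to $\sigma_*(\pi_1X)$. Theorem~\ref{thm:Main} is the combination of the next two results.

\begin{thm}\label{thm:SelfSimilar}
For each $n\ge 2$ there is a compact, connected, nonpositively curved cube complex of dimension $n$ that admits a hyperbolic self-similarity.
\end{thm}

\begin{thm}\label{thm:Consequences}
Let $\sigma$ be a hyperbolic self-similarity of an $n$--dimensional complex $X$, and let $G=\pi_1X$.
\begin{enumerate}
\item\label{item:Flat} Some convex subcomplex of $\widetilde X$ is an $n$--flat.
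\item\label{item:Morse} Every nontrivial element of $G$ is Morse.
\item\label{item:Torus} The ascending HNN extension of $G$ along $\sigma_*$ is torsion-free and word-hyperbolic.
\end{enumerate}
\end{thm}

When $X$ is a graph, assertion (\ref{item:Torus}) is an instance of I.~Kapovich's work on mapping tori of immersions \cite{Kapovich}.

To prove Theorem~\ref{thm:SelfSimilar} we must subdivide a complex and then identify cubes until the original complex reappears. Each cube carries a description of the larger cube from which it was cut, and of a bounded number of earlier ancestors. The identifications discard old descriptions. The idea of enforcing a hierarchy by routing a bounded amount of information through each tile comes from aperiodic tilings, notably the work of Robinson, Mozes and Goodman-Strauss \cite{Robinson,Mozes,GS}. The idea of a finite system that contains its own description is taken from Durand--Romashchenko--Shen \cite{DRS}.

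These methods control tilings of $\R^n$, but a cube complex also contains planes that fold or bend when projected to $\R^n$. Such planes are the reason that the aperiodic tiles of \cite{KP} do not rule out $\Z^2$ subgroups. In high dimensions we must also preserve the flag condition on links. Our main tool is a way of discarding information throughout an $n$--dimensional box that preserves nonpositive curvature and changes the group only by a relatively hyperbolic extension. It relies on the high-dimensional flag complexes without induced squares constructed by Januszkiewicz--\'Swi\k{a}tkowski \cite{JS}.

\subsection{Height and commensurators}

A subgroup $H\le G$ has \emph{infinite height} if there are arbitrarily large finite sets of cosets $g_iH$ for which $\bigcap g_iHg_i^{-1}$ is infinite. Hyperplane stabilizers of cocompactly cubulated groups have bounded packing \cite[Theorem~3.2]{HW}. In our examples they also satisfy the conclusion of the commensurator theorem \cite[Theorem~1.6]{HW}, although finite height fails.

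\begin{cor}\label{cor:Height}
Let $X$ be as in Theorem~\ref{thm:SelfSimilar}, and let $G=\pi_1X$.
\begin{enumerate}
\item The stabilizer of some hyperplane of $\widetilde X$ has infinite height.
\item Suppose $H\le G$ acts cocompactly on a convex subcomplex. For each $f\ne1$ there are only finitely many cosets $gH$ such that $gHg^{-1}$ contains a nontrivial power of $f$. In particular, if $H$ is nontrivial then it has finite index in its commensurator.
\end{enumerate}
\end{cor}

\subsection{Overview}

Section~\ref{sec:Pinching} contains a gluing lemma and the language in which our complexes are described. In Section~\ref{sec:Forgetting} we show how to discard information over a box.

Section~\ref{sec:Plans} is purely combinatorial. It defines a finite set of local descriptions and a rule for subdividing them. In Section~\ref{sec:Complex} we turn these descriptions into a cube complex and prove Theorem~\ref{thm:SelfSimilar}.

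Sections \ref{sec:Height} and~\ref{sec:Torus} prove Theorem~\ref{thm:Consequences} and Corollary~\ref{cor:Height}. They can be read independently of the construction.

\section{Pinching cube complexes}\label{sec:Pinching}

Apart from universal covers, our cube complexes are compact, but they need not be connected. We call a complex \emph{hyperbolic} if each component has word-hyperbolic fundamental group. A combinatorial map of nonpositively curved cube complexes is a \emph{local isometry} if it embeds each vertex link as a full subcomplex. Such a map is $\pi_1$--injective on each component. Its lifts to universal covers, called \emph{elevations}, are embeddings with convex image.

\begin{defn}[Peripheral map]
A local isometry $P\to Q$ is \emph{peripheral} if, for each component $C$ of $Q$, the group $\pi_1C$ is hyperbolic relative to the images of the fundamental groups of the components of $P$ that map to $C$. If there are no such components, this means that $\pi_1C$ is word-hyperbolic.
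\end{defn}

A peripheral subgroup that is itself relatively hyperbolic may be replaced by its own peripheral subgroups \cite[Corollary~1.14]{DS}. Hence compositions of peripheral maps are peripheral, and word-hyperbolic peripheral subgroups may be discarded. In particular, if $P\to Q$ is peripheral and $P$ is hyperbolic, then so is $Q$.

A local isometry $A\to R$ is \emph{malnormal} if no nontrivial deck transformation of the universal cover of a component of $R$ stabilizes two distinct elevations of components of $A$.

\begin{lem}[Pinching]\label{lem:Pinch}
Let $P$ and $R$ be nonpositively curved, let $A\subseteq P$ be a locally convex subcomplex, and let $f\colon A\to R$ be a local isometry. Then $Q=P\cup_fR$ is nonpositively curved and $P\to Q$ is a local isometry. If $R$ is hyperbolic and $f$ is malnormal, then $P\to Q$ is peripheral.
\end{lem}

\begin{proof}
Let $y$ be a vertex of $R$. Its link in $Q$ is obtained from its link in $R$ by attaching, for each $x\in f^{-1}(y)$, the link of $x$ in $P$ along the link of $x$ in $A$. Gluing two flag complexes along a subcomplex that is full in both produces a flag complex in which both are full. This proves the first assertion.

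The complex $Q$ is homotopy equivalent to a bipartite graph of spaces. Its vertex spaces are the components of $P$ and $R$, and its edge spaces are the components of $A$. At a component $R'$ of $R$, the incident edge groups form a malnormal family of quasiconvex subgroups of the hyperbolic group $\pi_1R'$. So $\pi_1R'$ is hyperbolic relative to them \cite[Theorem~7.11]{Bowditch}. Regard each vertex group coming from $P$ as hyperbolic relative to itself. Each edge group is now parabolic at its $P$ end and is a peripheral subgroup at its $R$ end, and distinct edges give distinct members of the peripheral structure there. In this situation the combination theorem says that the fundamental group of each component is hyperbolic relative to the vertex groups coming from $P$; see \cite[Theorem~0.1]{Dahmani} or \cite[Theorem~1.4]{BW}.
\end{proof}

From now on fix $n\ge2$. A \emph{box} is a product of $n$ compact intervals, some of which may be points. Let $T$ be a box or a torus, cubulated by a grid. Cells are open, and $e_0\le e$ means that $e_0$ is a face of $e$, possibly $e$ itself. Boxes in $T$ are always assumed to be embedded subcomplexes.

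\begin{defn}[System]
A \emph{system} $S$ over $T$ consists of a finite set $S(e)$ of \emph{states} for each cell $e$, together with restriction maps $S(e)\to S(e_0)$ for $e_0\le e$ that are compatible with composition. We identify $S$ with the cube complex that has one copy of $e$ for each state over $e$, attached according to the restriction maps.
\end{defn}

Gromov's link condition says that $S$ is nonpositively curved exactly when the following holds.
\begin{itemize}
\item[(F)] Let $e_1,\dots,e_k$, with $k\ge2$, be the edges of a cell $e$ at a vertex $z$. Suppose states over $e_1,\dots,e_k$ are given, and each two have a common extension over the square that they span. Then they have exactly one common extension over $e$.
\end{itemize}
Products of systems are formed cell by cell, so that $(S\times S')(e)=S(e)\times S'(e)$. A finite set is regarded as a constant system. Condition (F) passes to products. If $B\subseteq T$ is a box, then the part $S|_B$ lying over $B$ is locally convex in $S$.

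For a vertex $z$, the \emph{strata at $z$} are the sets on which the signs of all the $x_i-z_i$ are constant. We say that $S$ is \emph{conical} over a box $B$ if there is a vertex $z\in B$ such that all restriction maps between cells of $B$ in a common stratum at $z$ are bijections.

\begin{lem}\label{lem:Conical}
If $S$ is conical over $B$, then for each box $B'\subseteq B$ the components of $S|_{B'}$ are contractible.
\end{lem}

\begin{proof}
Replacing $z$ by the nearest point of $B'$, we may assume $B'=B$. The straight line contraction of $B$ to $z$ keeps each point in its stratum until the last moment. It therefore lifts to a deformation retraction of $S|_B$ onto the finite set $S(z)$.
\end{proof}

\section{Discarding information over a box}\label{sec:Forgetting}

In this section we identify many parallel copies of a system over a box in such a way that the number of states drops at every point of the box. The identification will be a peripheral map.

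Let $\Set C=\{0,1\}^n$ be the set of \emph{colors}. Suppose the vertices of a simplicial complex $L$ are colored by $\Set C$, with adjacent vertices colored differently. For $K\subseteq\Set C$, let $L(K)$ be the set of simplices whose set of colors is exactly $K$. The set $L(\varnothing)$ consists of the empty simplex. Passing to faces gives maps $L(K)\to L(K')$ for $K'\subseteq K$.

\begin{prop}[Januszkiewicz--\'Swi\k{a}tkowski]\label{prop:JS}
For each $q\ge2$ there is a finite flag complex $L$, colored by $\Set C$ as above, that has no induced $4$--cycle and satisfies
\[
 \abs{L(\Set C)}\ge q\,\abs{L(K)}>0\qquad\text{for all }K\subsetneq\Set C .
\]
\end{prop}

\begin{proof}
We use \cite[Proposition~19.1]{JS}. Given a simplex $\Delta$ and a finite group for each codimension--$1$ face, it provides a simplex of finite groups with the trivial group at $\Delta$, the given groups at the codimension--$1$ faces, and a systolic development. Take $\Delta$ with $2^n+1$ vertices and groups of order $q$, and let $L$ be the link of a vertex of the development. Links in a systolic complex are flag and have no induced $4$--cycle. The complex $L$ is finite, and it is colored by the remaining vertices of $\Delta$. Each simplex that is not top-dimensional lies in at least $q$ top-dimensional simplices. Each top-dimensional simplex has exactly one face in $L(K)$, so the inequality follows.
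\end{proof}

A \emph{checkered box} is an $n$--dimensional box that has been cut by finitely many coordinate hyperplanes into closed boxes, called \emph{bricks}. Index the bricks by integer vectors, starting from the lowest corner, and color each brick by its index modulo~$2$. Distinct bricks of the same color are disjoint. Put
\begin{equation}\label{eqn:K}
 K(z)=\{\,k\in\Set C\mid \text{no brick of color $k$ contains $z$}\,\}.
\end{equation}
Since the bricks cover the box, $K(z)$ is always a proper subset of $\Set C$. Given $L$ as in Proposition~\ref{prop:JS}, let $D$ be the system with $D(e)=L(K(e))$. Passing to faces defines a map from the constant system $L(\Set C)$ to $D$.

\begin{prop}[Discarding is peripheral]\label{prop:Forget}
Let $P$ be a nonpositively curved system over $T$, and let $Z\subseteq T$ be a box contained in a checkered box. Let $W$ be a nonpositively curved, hyperbolic system over $Z$ that is conical over the intersection of $Z$ with each brick. Suppose a union $A$ of components of $P|_Z$ is identified, as a system, with a union of components of $L(\Set C)\times W$. Let $Q$ be obtained by gluing $P$ to $D\times W$ along the resulting map $A\to D\times W$. Then $Q$ is nonpositively curved and $P\to Q$ is peripheral.
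\end{prop}

\begin{proof}
Adding hyperbolic components to a complex is a peripheral map. So we may add to $P$ the missing components of $L(\Set C)\times W$, and assume that $A=L(\Set C)\times W$.

Let $H_1,\dots,H_t$ be the nonempty intersections of bricks with $Z$, each with the color of its brick. Define $K_j(z)$ as in \eqref{eqn:K}, using only $H_1,\dots,H_j$. For $J\subseteq\Set C$ let $E(J,j)$ be the system over $Z$ whose set of states over $e$ is
\[
 L\bigl(J\cap K_j(e)\bigr)\times W(e).
\]
Thus $E(\Set C,0)=A$ and $E(\Set C,t)=D\times W$. If $e_1,\dots,e_d$ are the edges of a cell $e$ at one of its vertices, then
\begin{equation}\label{eqn:Edges}
 K_j(e)=K_j(e_1)\cup\dots\cup K_j(e_d).
\end{equation}
Indeed, if each $e_i$ lies in a brick of color $k$, then these bricks share a point, so they coincide and contain $e$. Since $L$ is flag and $W$ satisfies (F), it follows that $E(J,j)$ satisfies (F).

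Suppose $H_j$ has color $k\in J$, and let $B\subseteq H_j$ be a box. Forgetting the vertex of color $k$ gives a map
\[
 f\colon E(J,j-1)|_B\longrightarrow R:=E(J,j)|_B=E\bigl(J-\{k\},j-1\bigr)|_B .
\]

\emph{Step 1: The map $f$ is a malnormal local isometry.}
For a vertex $u$ of $L$, let $R_u\subseteq R$ consist of the states $(\tau,w)$ such that every vertex of $\tau$ is adjacent to $u$. This subcomplex is locally convex by \eqref{eqn:Edges}. The map $f$ is the disjoint union of the inclusions of the $R_u$, where $u$ ranges over the vertices of color $k$. So $f$ is a local isometry.

Let $u$ and $v$ be distinct, nonadjacent vertices of $L$. As $L$ has no induced $4$--cycle, their common neighbors span a single simplex, possibly empty. Let $J_0$ be its set of colors. Then $R_u\cap R_v$ is isomorphic to the restriction of $W$ to the set of those points of $B$ that lie, for each color in $J-\{k\}-J_0$, in one of $H_1,\dots,H_{j-1}$ of that color. This set is a disjoint union of boxes in $H_j$. By Lemma~\ref{lem:Conical}, the components of $R_u\cap R_v$ are contractible. Hence each component of its preimage in a universal cover is compact.

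Now suppose a deck transformation $g\ne1$ stabilizes distinct elevations $Y$ and $Y'$ of components of $R_u$ and $R_{u'}$, where $u$ and $u'$ have color $k$. Note that $g$ has infinite order. If $Y$ meets $Y'$, then $u\ne u'$, and $g$ stabilizes the compact set $Y\cap Y'$. This is impossible.

If $Y$ and $Y'$ are disjoint, let $\varepsilon$ be the first edge of a shortest edge path from $Y$ to $Y'$. Its dual hyperplane is one of the finitely many that separate $Y$ from $Y'$, so some positive power of $g$ stabilizes this hyperplane. That power also stabilizes the intersection $C$ of $Y$ with the carrier of the hyperplane. The subcomplex $C$ is convex, and the carrier contains $C\times\varepsilon$.

Since $\varepsilon$ leaves $Y$, its simplex has a vertex $v$ that is not adjacent to $u$. We have $v\ne u$, because the color $k$ does not occur in $R$. We claim that $v$ belongs to the simplex of $\{x\}\times\varepsilon$ for every vertex $x$ of $C$. Suppose this holds at one end of an edge $\gamma$ of $C$. Then $v$ belongs to the simplex of the square $\gamma\times\varepsilon$. It does not belong to the simplex of $\gamma$, since $\gamma\subseteq Y$. By \eqref{eqn:Edges}, the claim holds at the other end of $\gamma$, and so it holds throughout $C$.

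Consequently every vertex of the simplex of a cell of $C$ is adjacent to $v$ as well as to $u$. Thus $C$ maps into $R_u\cap R_v$ and is compact. This is again impossible.

\emph{Step 2: If a box $B$ lies in some $H_i$, then $E(J,j)|_B$ is hyperbolic for all $J$ and $j$.}
We induct on $j$. For $j=0$ the components are contractible by Lemma~\ref{lem:Conical}. For $j>0$, let $k$ be the color of $H_j$. If $k\notin J$ or $B\cap H_j=\varnothing$, then $E(J,j)|_B=E(J,j-1)|_B$. Otherwise $E(J,j)|_B$ is obtained by gluing $E(J,j-1)|_B$ to $E(J-\{k\},j-1)|_{B\cap H_j}$ along the map $f$ for the box $B\cap H_j$. Both complexes are hyperbolic by induction, so Step~1 and Lemma~\ref{lem:Pinch} apply.

\emph{Step 3.}
The map $P\to Q$ is a composition of $t$ maps. The $j$th replaces $E(\Set C,j-1)$ by $E(\Set C,j)$, by gluing along the map $f$ for the box $H_j$. Each of these maps is peripheral by Steps 1 and~2 and Lemma~\ref{lem:Pinch}.
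\end{proof}

\section{Plans and their subdivision}\label{sec:Plans}

A plan specifies which pieces of information are stored at each point of $\R^n$. There are two types of storage. A \emph{record} will hold a description of an ancestor of the point in a hierarchy of cubes. A \emph{buffer} will hold a simplex of $L$. Over certain boxes a record is absorbed into a buffer, as in Proposition~\ref{prop:Forget}.

In this section we decide only where these things happen. No values are assigned and $L$ is not used. This order of choices is what keeps the construction from being circular.

\subsection{Zones}

In this section a \emph{cell} is an open cell of the unit grid in $\R^n$, and $\St(c)$ is the union of the cells $e\ge c$. For $z\in\R^n$, define a cell $\near z$ as follows. Its $i$th factor is $\{k\}$ if $\abs{z_i-k}<1/3$ for an integer $k$, and otherwise it is the interval $(k,k+1)$ containing $z_i$. Thus $\near z$ is a face of the cell containing $z$, and $\near{z'}\le\near z$ for all $z'$ sufficiently close to $z$.

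Choose rational numbers
\[
 1/3>a_0>a_1'>a_1>a_2'>\dots>a_{n-1}>a_n'>0 .
\]
The \emph{zone} $Z_c$ of a $d$--cell $c$ is the box obtained by replacing each factor $\{k\}$ of $c$ with $[k-a_d,k+a_d]$, and each factor $(k,k+1)$ with $[k+a_d',k+1-a_d']$.

\begin{lem}\label{lem:Zones}
The interiors of the zones cover $\R^n$. If $z\in Z_c$, then $z\in\St(c)$ and $\near z\le c$. If $Z_c$ meets $Z_e$ and $\dim c\le\dim e$, then $c\le e$.
\end{lem}

\begin{proof}
Let $\delta_1\ge\dots\ge\delta_n$ be the distances from the coordinates of $z$ to $\Z$. Take the largest $d$ with $\delta_d>a_d'$, or $d=0$ if there is none. If $d<n$, then $\delta_{d+1}\le a_{d+1}'<a_d$. So $z$ is interior to the zone of a $d$--cell. The second assertion is immediate. For the third, a direction tangent to $c$ and normal to $e$ would give $a'_{\dim c}\le a_{\dim e}$, which is false.
\end{proof}

Put $\Sigma_{n+1}=\frac13\Z$. For $d=n,\dots,0$ choose a discrete, $\Z$--invariant set $\Sigma_d$ of rational numbers containing those of $\pm a_d$, $\pm a_d'$ that are defined. We require that the sets $\Sigma_0,\dots,\Sigma_{n+1}$ be pairwise disjoint, and that
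\begin{equation}\label{eqn:Fine}
\begin{gathered}
\text{a closed interval between consecutive points of $\Sigma_d$}\\
\text{contains at most one point of $\Sigma_{d+1}\cup\dots\cup\Sigma_{n+1}$.}
\end{gathered}
\end{equation}
The hyperplanes $x_i\in\Sigma_d$ make the zone of each $d$--cell into a checkered box. Let $N$ be a common denominator of all the sets $\Sigma_d$. It is a multiple of $3$. Congruences of cells modulo $N$ refer to translation by $N\Z^n$.

\subsection{Plans}

The \emph{buffers} are the elements of $\{0,\dots,n\}^2$.

\begin{defn}[Plan]
A \emph{plan} on an open set $U\subseteq\R^n$ consists of the following data, all constant on the cells of some rescaled grid, subject to the axioms below.
\begin{itemize}
\item A finite, linearly ordered set of \emph{records}, in which some pairs of consecutive records are \emph{linked}.
\item For each record $r$, an open set $U_r\subseteq U$, called its \emph{support}, and a \emph{position} function $p_r$ from $U_r$ to the set of cells modulo $N$.
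\item For each record $r$, a locally constant function $\beta_r$ from $U\cap\partial U_r$ to the set of buffers.
\item For each buffer $b$, a function $K_b$ from $U$ to the proper subsets of $\Set C$.
\end{itemize}
A record $r$ is \emph{present} at $z$ if $z\in U_r$. It has a \emph{wall} at $z$ if it is present there and $p_r$ is not constant near $z$. It \emph{ends in $b$} at $z$ if $z\in\partial U_r$ and $\beta_r(z)=b$. A record is \emph{busy} at $z$ if it has a wall or ends there. A buffer $b$ is \emph{busy} at $z$ if a record ends in $b$ at $z$ or if $K_b$ is not constant near $z$. A \emph{feature} at $z$ is either a record with a wall at $z$, or a busy buffer together with the record, if any, that ends in it. The axioms are required at each $z\in U$.
\begin{enumerate}
\item[(P1)] If $r<r'$ are linked and present at $z$, then there is a map $h(w)=\rho w+v$, with $\rho>0$, such that $p_r(w)\equiv\near{h(w)}$ and $p_{r'}(w)\equiv\near{h(w)/N}$ modulo $N$ for $w$ near $z$. A record with a wall at $z$ is linked to a later record that is present at $z$.
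\item[(P2)] Suppose $r$ ends in $b$ at $z$. Near $z$, the complement of $U_r$ coincides with a box and $p_r$ is constant on $U_r$. No record linked to $r$ is busy at $z$, and no other record ends in $b$ at $z$.
\item[(P3)] Given a buffer $b$, let $O$ be the support of the record that ends in $b$ at $z$, or $O=\varnothing$ if there is none. Near $z$, the function $K_b$ is constant on $O$, and for each color $k$ the set $\{\,w\notin O\mid k\notin K_b(w)\,\}$ is empty or coincides with a box.
\item[(P4)] For each $i$, the data of at most one feature at $z$ depend on the $i$th coordinate near $z$.
\end{enumerate}
\end{defn}

The axioms are local and are preserved by dilation. By (P4), at most $n$ records and at most $n$ buffers are busy at any point. When we restrict a plan to an open subset, we discard the records whose supports become empty. Set
\[
 m=3n+3^{n+1}.
\]

\begin{defn}[Kind]
A \emph{kind} with \emph{center} $c$ is a plan on $\St(c)$ that is constant on cells and has at most $m$ records, all with nonempty support, such that the first record has support $\St(c)$ and position $z\mapsto\near{z/N}$. We identify kinds that differ by a translation in $N^2\Z^n$ or by an order-preserving renaming of records. The set of kinds is denoted $\Set K$.
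\end{defn}

The set $\Set K$ is finite. If $\kappa$ has center $c$ and $e\ge c$, then the restriction $\kappa|e$ of $\kappa$ to $\St(e)$ is a kind with center $e$. A record or buffer of $\kappa|e$ that is not busy at the points of $e$ is not busy anywhere in $\St(e)$, and such a record is present throughout $\St(e)$.

\subsection{Subdivision}

Let $\kappa$ be a kind with center $c$. We go through the cells $e\ge c$ in order of decreasing dimension and try to choose a record for each. Call a record of $\kappa|e$ \emph{blocked} if it is busy at $e$ or has been chosen for a cell $e'>e$. Call it \emph{eligible} if it is not the first record, is not blocked, and is not linked to a blocked record. If there is an eligible record, let $r(e)$ be the first one, and let $b(e)$ be the first of the $n+1$ buffers $(\dim e,0),\dots,(\dim e,n)$ that is not busy at $e$. We then say that $\kappa$ has a \emph{vault} at $e$. These choices depend only on $\kappa|e$.

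At most $n+3^n-1$ records are blocked at $e$. Hence
\begin{equation}\label{eqn:Count}
 \text{if there is no vault at $e$, then $\kappa|e$ has fewer than $m$ records.}
\end{equation}
By Lemma~\ref{lem:Zones}, two vaults whose zones meet have distinct buffers, and their records are distinct and not linked.

We now define $\Psi_{n+1}(\kappa),\dots,\Psi_0(\kappa)$ on $\St(c)$. To form $\Psi_{n+1}(\kappa)$, add a \emph{new record} at the beginning of the list, with support $\St(c)$ and position $z\mapsto\near z$, and link it to the first record of $\kappa$. To form $\Psi_d(\kappa)$ from $\Psi_{d+1}(\kappa)$, \emph{insert} each vault at a $d$--cell $e$. This means that we remove $Z_e$ from the support of $r(e)$, set $\beta_{r(e)}=b(e)$ on $\partial Z_e$, and redefine $K_{b(e)}$ on $Z_e$ to be the function \eqref{eqn:K}.

\begin{lem}\label{lem:Refine}
Let $\kappa$ be a kind with center $c$.
\begin{enumerate}
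\item\label{item:IsPlan} Inserting any set of its vaults into $\Psi_{n+1}(\kappa)$ gives a plan that is constant on the cells of the grid of mesh $1/N$.
\item\label{item:Local} Let $e\ge c$. The plans $\Psi_d(\kappa)$ and $\Psi_d(\kappa|e)$ agree near $z$ if $\near z\ge e$. They also agree near $z$ if $z\in Z_e$ and $d\ge\dim e$.
\item\label{item:Bound} If $\near z\ge c$, then the restriction of $\Psi_0(\kappa)$ to a small neighborhood of $z$ has at most $m$ records.
\end{enumerate}
\end{lem}

\begin{proof}
(\ref{item:IsPlan}) The new link satisfies (P1) with $h$ the identity, and neither of its records is used by a vault. If an old record has a wall in $Z_e$, then it is blocked at $e$, so the vault at $e$ does not remove its successor. This proves (P1).

Consider the vault at $e$. The records linked to $r(e)$ are old records that are not busy on $Z_e$ in $\kappa$, and no vault meeting $Z_e$ uses them. Conversely, a record that ends at a point of $Z_e$ in $\kappa$ is blocked, so it is neither equal nor linked to $r(e)$. Before the vault is inserted, neither $r(e)$ nor $b(e)$ is busy on $Z_e$. These facts give (P2) and (P3), since bricks of the same color are disjoint.

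Near $z$, the data of an old feature can depend on the $i$th coordinate only if $z_i\in\Z$. For the new record this requires $z_i\in\Z\pm\frac13$, and for a vault at a $d$--cell it requires $z_i\in\Sigma_d$. These sets are disjoint, and $z$ lies in the zone of at most one $d$--cell. So (P4) holds.

(\ref{item:Local}) In either case, Lemma~\ref{lem:Zones} shows that every cell of dimension at least $d$ whose zone contains $z$ has $e$ as a face.

(\ref{item:Bound}) The point $z$ is interior to some zone $Z_e$, and $e\ge\near z\ge c$. The records near $z$ are the new record and some records of $\kappa|e$. Either $r(e)$ has been removed near $z$, or \eqref{eqn:Count} applies.
\end{proof}

As $3$ divides $N$, the cell $\near{w/N}$ is constant as $w$ ranges over a cell $e$. Denote it by $e^\uparrow$. If $\kappa$ has center $c\le e^\uparrow$, dilate $\Psi_0(\kappa)$ by the factor $N$ and restrict it to $\St(e)$. By Lemma~\ref{lem:Refine} the result is a kind, which we denote $\kappa[e]$. Whenever the terms are defined, we have
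\begin{equation}\label{eqn:Child}
 \kappa[e_0]\,|\,e=\kappa[e]\quad\text{for }e_0\le e,
 \qquad\qquad
 (\kappa|c')[e]=\kappa[e]\quad\text{for }c\le c'\le e^\uparrow .
\end{equation}

Let $\Omega(c)$ be the closure of the union of the cells $e$ with $e^\uparrow=c$. Every cell $e\subseteq\Omega(c)$ satisfies $e^\uparrow\ge c$. The set $\Omega(c)$ is a box with sides of length at most $2N/3$, so its cells are distinct modulo $N$.

\begin{defn}
The \emph{children} of a kind $\kappa$ with center $c$ are the kinds $\kappa[e]$ with $e\subseteq\Omega(c)$.
\end{defn}

A child of $\kappa$ is thus determined by $\kappa$ and by its own center modulo $N$.

\section{A self-similar cube complex}\label{sec:Complex}

The finite set $\Set K$ is now fixed. Choose $L$ as in Proposition~\ref{prop:JS} with $q=2^{\abs{\Set C}}\abs{\Set K}$. Then we can fix an injection
\[
 \iota\colon\ \Set K\times\bigsqcup_{K\subsetneq\Set C}L(K)\longrightarrow L(\Set C).
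\]

\subsection{The system of a plan}

Let $\Lambda$ be a plan that is constant on the cells of a grid. We define a system $S(\Lambda)$ on the cells in its domain. A state over $e$ assigns
\begin{itemize}
\item to each record $r$ present at $e$, a kind $x_r$ whose center is congruent to $p_r(e)$ modulo $N$, and
\item to each buffer $b$, a simplex $x_b\in L(K_b(e))$.
\end{itemize}
We require that $x_r$ be a child of $x_{r'}$ whenever $r<r'$ are linked and present at $e$.

Restriction to a face $e_0$ is defined as follows. If $r$ is present at $e_0$, then (P1) shows that the center of $x_r$ is a face of a unique cell $c$ congruent to $p_r(e_0)$. We replace $x_r$ by $x_r|c$. If $r$ is present at $e$ and ends in $b$ at $e_0$, we drop $x_r$ and replace $x_b$ by $\iota(x_r,x_b)$. Finally we replace the simplex in each buffer $b$ by its face with colors $K_b(e_0)$.

\begin{lem}\label{lem:PlanNPC}
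These rules define a system, and it satisfies \textup{(F)}.
\end{lem}

\begin{proof}
Axioms (P2) and (P3) show that the indicated faces exist and that restriction is compatible with composition. We check that it respects links.

Let $r<r'$ be linked and present at $z_0\in e_0$. Choose $z\in e$ close to $z_0$, and let $h$ be as in (P1). Let $\mu$ be any kind whose center is congruent to $p_{r'}(e)$. After adding a vector of $N^2\Z^n$ to $h$, the center of $\mu$ is $c=\near{h(z)/N}$. Put $c_0=\near{h(z_0)/N}$, $f=\near{h(z)}$ and $f_0=\near{h(z_0)}$. Then $f\subseteq\Omega(c)$ and $f_0\subseteq\Omega(c_0)$, and \eqref{eqn:Child} gives
\begin{equation}\label{eqn:Link}
 \mu[f]\,|\,f_0=\mu[f_0]=(\mu|c_0)[f_0].
\end{equation}
In words, $\mu$ has exactly one child in position $p_r(e)$, and this child restricts to the child of $\mu|c_0$ in position $p_r(e_0)$. So restriction respects links.

To verify (F), fix a state $s$ over a vertex $z$ and consider its extensions over a cell $e\ge z$. We first treat the records present at $z$, from last to first. A record without a wall at $z$ must keep its value. A record with a wall at $z$ must take the appropriate child of the value of its successor. By \eqref{eqn:Link}, these forced values restrict to those of $s$ and satisfy all links between records present at $z$.

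It remains to choose, for each buffer $b$, the value $x_b$ and the value $x_r$ of the record that ends in $b$ at $z$, if there is such a record and it is present at $e$. By (P2), a record linked to $r$ is either absent near $z$ or keeps its value from $s$. So the choices for different buffers are independent, and we may verify (F) for one buffer at a time. Let $O$ be as in (P3), and let $e_1,\dots,e_k$ be the edges of $e$ at $z$.

Suppose $e$ misses $O$. Then a choice over $e$ is a simplex in $L(K_b(e))$ containing the simplex given by $s$. By (P3) we have $K_b(e)=\bigcup K_b(e_i)$, so (F) holds because $L$ is flag.

Suppose $e\subseteq O$. The complement of $O$ is a box near $z$, so some edge, say $e_1$, lies in $O$. The possible choices $(x_r,x_b)$ are the same over $e_1$, over $e$, and over the squares between them, and restriction does not change them. Hence the choice over $e_1$ determines exactly one choice over $e$. The squares spanned by $e_1$ and $e_i$ show that it restricts correctly to each $e_i$.
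\end{proof}

From now on all systems use the grid of mesh $1/N$, whose cells we call \emph{small cells}.

Let $\kappa$ be a kind with center $c$, and let $\Lambda$ be obtained from $\Psi_{n+1}(\kappa)$ by inserting some of the vaults. Consider another vault, with zone $Z_e$, record $r$ and buffer $b$. To \emph{omit} this vault from $\Lambda$ means to delete $r$ and its links and to set $K_b=\varnothing$. Since $r$, $b$ and the records linked to $r$ are not busy on $Z_e$, the result is a plan near $Z_e$. Let $W$ be its system over a box $Z\subseteq Z_e$.

The restriction maps of $S(\Lambda)|_Z$ change neither $x_r$ and $x_b$ nor the values of the records linked to $r$. Therefore:
\begin{itemize}
\item[($*$)] Replacing $(x_r,x_b)$ by $\iota(x_r,x_b)$ identifies $S(\Lambda)|_Z$ with a union of components of $L(\Set C)\times W$. Inserting the vault replaces this union by $D\times W$, attached as in Proposition~\ref{prop:Forget}.
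\end{itemize}
The same is true if several other vaults whose zones contain $Z$ have already been omitted, since vaults whose zones meet have distinct buffers and distinct, unlinked records. Suppose furthermore that all vaults inserted so far are at cells of dimension at least $\dim e$. Those that meet $Z_e$ are then at cells of strictly larger dimension. By \eqref{eqn:Fine}, the system $W$ is conical over each brick.

\begin{lem}[Hyperbolicity over a box]\label{lem:Static}
List the vaults of $\kappa$ in order of decreasing dimension, and let $B\subseteq\St(c)$ be a box. Insert the first $j$ vaults into $\Psi_{n+1}(\kappa)$, and omit a set $\Set F$ of later vaults whose zones contain $B$. The resulting system $S(j,\Set F,B)$ over $B$ is hyperbolic.
\end{lem}

\begin{proof}
We induct on $j$. Let $j=0$. The value of the new record is determined by the value of the next record, so it can be ignored. The remaining data are constant on the unit cells of $\St(c)$. So the system is conical over $B$, and its components are contractible.

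Let $j>0$, and let $v$ be the $j$th vault, with zone $Z_e$. If $Z=B\cap Z_e$ is empty, then inserting $v$ changes nothing over $B$. Otherwise ($*$) shows that $S(j,\Set F,B)$ is obtained from $S(j-1,\Set F,B)$ as in Proposition~\ref{prop:Forget}, with $W=S(j-1,\Set F\cup\{v\},Z)$. The last two systems are nonpositively curved by Lemma~\ref{lem:PlanNPC} and hyperbolic by induction. Proposition~\ref{prop:Forget} completes the proof.
\end{proof}

\subsection{States that describe their own plan}

For a small cell $\varepsilon$, write $\near\varepsilon$ for the common value of $\near z$ with $z\in\varepsilon$. For $0\le d\le n+1$ we define a system $X_d$ over the torus $\R^n/N\Z^n$. A state over $\varepsilon$ is a pair $(\kappa,s)$ such that
\begin{itemize}
\item $\kappa$ is a kind whose center is congruent to $\near\varepsilon$ modulo $N$, and
\item $s$ is a state of $S(\Psi_d(\kappa))$ over $\varepsilon$ in which the new record has the value $\kappa$.
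\end{itemize}
Here $\varepsilon$ is lifted to $\R^n$ so that $\near\varepsilon$ is the center of $\kappa$. To restrict to a face $\varepsilon_0$, replace $\kappa$ by $\kappa|\near{\varepsilon_0}$ and restrict $s$ in $S(\Psi_d(\kappa))$. This gives a state over $\varepsilon_0$ by Lemma~\ref{lem:Refine}(\ref{item:Local}).

The first entry of a state can be read off from the second. So Lemma~\ref{lem:Refine}(\ref{item:Local}) also identifies the link of a vertex $(\kappa,s)$ of $X_d$ with the link of $s$ in $S(\Psi_d(\kappa))$. By Lemma~\ref{lem:PlanNPC}, each $X_d$ is a compact nonpositively curved cube complex.

\begin{prop}[Self-similarity]\label{prop:Fixed}
The cube complex $X_{n+1}$ is isomorphic to $X_0^{[N]}$.
\end{prop}

\begin{proof}
Dilate $X_0$ by $N$, so that it lies over $\R^n/N^2\Z^n$ with the unit grid. A cell over $e$ is then a pair $(\mu,s)$, where $\mu$ is a kind with center $e^\uparrow$ and $s$ is a state of the plan $\mu[e]$ over $e$ whose first record has the value $\mu$. A cell of $X_0^{[N]}$ is a triple $(\mu,s,\varepsilon)$, where $\varepsilon$ is a small cell in $e$.

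Given such a triple, note that $\near\varepsilon\le e$, so $\near\varepsilon\subseteq\Omega(e^\uparrow)$. Let $\kappa=\mu[\near\varepsilon]$. This is a child of $\mu$, and $\kappa|e=\mu[e]$. Thus $s$ is a state of the plan $\kappa$ over $\varepsilon$. Giving the new record the value $\kappa$ extends it to a state of $\Psi_{n+1}(\kappa)$, and we obtain a cell of $X_{n+1}$.

Conversely, take a cell of $X_{n+1}$ over $\varepsilon$ with first entry $\kappa$, and let $e$ be the unit cell containing $\varepsilon$. Dropping the new record leaves a state $s$ of $\kappa|e$. Let $\mu$ be the value of its first record. After translating $\kappa$ by an element of $N^2\Z^n$, the center of $\mu$ is $e^\uparrow$. The new link says that $\kappa$ is a child of $\mu$. Hence $\kappa=\mu[\near\varepsilon]$ and $\kappa|e=\mu[e]$, so $(\mu,s,\varepsilon)$ is a cell of $X_0^{[N]}$. The two constructions are mutually inverse.

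Finally let $\varepsilon_0\le\varepsilon$ lie in the unit cell $e_0\le e$. In both complexes $s$ is restricted using the plan $\kappa|e_0=\mu[e_0]$. Moreover \eqref{eqn:Child} gives $\kappa|\near{\varepsilon_0}=(\mu|e_0^\uparrow)[\near{\varepsilon_0}]$. So the bijection respects faces.
\end{proof}

\begin{prop}\label{prop:Stage}
For $0\le d\le n$ there is a peripheral map $X_{d+1}\to X_d$.
\end{prop}

\begin{proof}
The two systems agree away from the zones of the $d$--cells. These zones are disjoint, so we may treat them one at a time. Let $Z=Z_c$ be one of them. If $(\kappa,s)$ lies over a small cell of $Z$, then the center of $\kappa$ is a face of $c$, and $\lambda=\kappa|c$ is defined. It is unchanged by restriction. So the parts of $X_{d+1}$ and $X_d$ over $Z$ split as disjoint unions according to $\lambda$, and we may also treat one $\lambda$ at a time.

By Lemma~\ref{lem:Refine}(\ref{item:Local}), for $i\in\{d,d+1\}$ the part of $X_i|_Z$ belonging to $\lambda$ is the union of those components of $S(\Psi_i(\lambda))|_Z$ on which the value of the new record restricts to $\lambda$. If $\lambda$ has no vault at $c$, the two parts coincide.

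Otherwise omit the vault at $c$ from $\Psi_{d+1}(\lambda)$. In the resulting system over $Z$, let $W$ be the union of the components on which the value of the new record restricts to $\lambda$. Then $W$ is nonpositively curved, is conical over each brick, and is hyperbolic by Lemma~\ref{lem:Static}. By ($*$), the change from $X_{d+1}$ to $X_d$ is the operation of Proposition~\ref{prop:Forget}.
\end{proof}

\begin{lem}\label{lem:Nonempty}
The complex $X_0$ contains an $n$--cube.
\end{lem}

\begin{proof}
Let $\kappa_2$ be a kind that is centered at an $n$--cell $c_2$, has a single record, and has $K_b=\varnothing$ for all $b$. Choose $n$--cells $c_1\subseteq\Omega(c_2)$ and $c_0\subseteq\Omega(c_1)$. The kind $\kappa_1=\kappa_2[c_1]$ has two records, and neither is busy. So $\kappa_1$ has a vault at $c_1$ that uses the second record. The small cell $c_0/N$ lies in the zone of this vault. Hence $\kappa_1[c_0]$ has exactly two records, with positions $c_1$ and $c_2$. Give them the values $\kappa_1$ and $\kappa_2$, and fill the buffers arbitrarily. The link is satisfied, and we obtain a state of $X_0$ over $c_0/N$.
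\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SelfSimilar}]
Propositions \ref{prop:Fixed} and~\ref{prop:Stage} give a peripheral map $\phi\colon X_0^{[N]}\to X_0$. Its iterates $\phi^j\colon X_0^{[N^j]}\to X_0$ are also peripheral.

The map $\phi$ induces a self-map of the finite set of components of $X_0$. It preserves the subset of $n$--dimensional components, which is nonempty by Lemma~\ref{lem:Nonempty}. Let $X$ be a periodic component in this subset, with period $t$. Then $\pi_1X$ is hyperbolic relative to the images of the fundamental groups of the components that $\phi^t$ maps to $X$.

The only periodic component among these is $X$ itself. A nonperiodic component misses the image of $\phi^j$ for large $j$. It is therefore hyperbolic, and its fundamental group can be discarded from the peripheral structure. So $\phi^t$ restricts to a hyperbolic self-similarity of $X$, with $M=N^t$.
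\end{proof}

\section{Flats, Morse elements and height}\label{sec:Height}

For the rest of the paper, $\sigma\colon X^{[M]}\to X$ is any hyperbolic self-similarity of an $n$--dimensional complex, and $G=\pi_1X$. A lift $\tilde\sigma\colon\widetilde X\to\widetilde X$ has convex image. It multiplies both $\CAT(0)$ distances and combinatorial distances by $M$.

\begin{proof}[Proof of Theorem~\ref{thm:Consequences}\textup{(\ref{item:Flat})} and \textup{(\ref{item:Morse})}]
The image of an $n$--cube under $\tilde\sigma^j$ is a convex subcomplex isomorphic to $[0,M^j]^n$. Translate the centers of these subcomplexes into a fixed compact set. A subsequence converges to a convex $n$--flat.

By \cite[Corollary~1.14]{DS}, the group $G$ is hyperbolic relative to $\sigma_*^j(G)$ for every $j\ge1$. The translation lengths of nontrivial elements of $G$ have a lower bound $\tau>0$, so those of nontrivial elements of $\sigma_*^j(G)$ are at least $M^j\tau$. Thus a given $g\ne1$ is not conjugate into $\sigma_*^j(G)$ once $j$ is large. It has infinite order, so it is loxodromic for that peripheral structure.

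Loxodromic elements are Morse. Indeed, the maximal elementary subgroup containing $g$ can be added to the peripheral structure \cite{Osin}, and quasigeodesics with endpoints near a peripheral subgroup stay near it \cite[Lemma~4.15]{DS}.
\end{proof}

The second half of the following proof adapts \cite[Lemma~8.4]{HW}.

\begin{proof}[Proof of Corollary~\ref{cor:Height}]
Fix $k$, and choose a strip $[0,k]\times\R$ in an $n$--flat. Two of the paths $[0,k]\times\{i\}$, with $i\in\Z$, have the same projection to $X$. The nontrivial deck transformation that carries one to the other stabilizes the $k$ hyperplanes crossing both. There are only finitely many orbits of hyperplanes and $k$ is arbitrary, so some hyperplane stabilizer has infinite height.

Now let $H$ act cocompactly on a convex subcomplex $Y$. If $gHg^{-1}$ contains a nontrivial power of $f$, then $gY$ contains a line parallel to a fixed axis of $f$. Since $f$ is Morse, the flat strips along this axis have bounded width. So all such translates $gY$ meet a fixed ball. By properness and cocompactness, this happens for only finitely many cosets $gH$. If $1\ne f\in H$, then every coset $gH$ in the commensurator of $H$ is among them.
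\end{proof}

\section{The mapping torus is hyperbolic}\label{sec:Torus}

Let $\Gamma$ be the ascending HNN extension of $G$ along $\sigma_*$, and let $E$ be the universal cover of the mapping torus of $\sigma$. The space $E$ is a tree of copies of $\widetilde X$. Each edge space $\widetilde X\times[0,1]$ has a \emph{narrow} end, attached isomorphically to a vertex space, and a \emph{wide} end, attached by $\tilde\sigma$. Assign integer heights to the vertex spaces so that the narrow end of each edge space is one unit higher than its wide end.

We call the translates of $\tilde\sigma(\widetilde X)$ in $\widetilde X$ \emph{sheets}. They are indexed by the cosets of $\sigma_*(G)$, and so are the edge spaces whose wide ends lie in a given vertex space.

We will prove a subquadratic isoperimetric inequality for $E$. The \emph{area} of a loop is the number of loops of length at most a fixed large constant that are needed to fill it. This gives the Dehn function of $\Gamma$, up to the usual equivalence.

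\begin{lem}\label{lem:VertexArea}
A loop of length $\ell\ge2$ in a vertex space has area $O(\ell\log\ell)$ in $E$.
\end{lem}

\begin{proof}
Let $F(\ell)$ be the largest area in $E$ of a $\CAT(0)$ geodesic triangle in $\widetilde X$ with perimeter at most $\ell$. We use the description of triangles in a relatively hyperbolic group \cite[Section~8.1.3]{DS}, as stated in \cite[Theorem~5.5]{HW}. It gives a constant $\delta$ such that, for each triangle with vertices $x_1,x_2,x_3$, there are points $y_1,y_2,y_3$ with the following properties. Each $y_i$ is within $\delta$ of both sides at $x_i$, and the $y_i$ either coincide or lie in a common sheet.

By convexity of the metric, the side $[x_i,x_j]$ and the path $[x_i,y_i][y_i,y_j][y_j,x_j]$ form a loop of area $O(\ell+1)$. So it remains to fill the triangle $y_1y_2y_3$, whose perimeter is at most $\ell+6\delta$. If this triangle is not a point, it lies in a sheet. Pushing it across the corresponding edge space costs area $O(\ell+1)$ and divides its perimeter by $M$. Therefore
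\[
 F(\ell)\le O(\ell+1)+F\bigl((\ell+6\delta)/M\bigr),
\]
and so $F(\ell)=O(\ell+1)$.

Repeated bisection cuts an edge loop of length $\ell$ into $O(\ell)$ geodesic triangles. They fall into $O(\log\ell)$ generations, each with total perimeter at most $2\ell$. The lemma follows.
\end{proof}

In the next lemma it is essential that the coefficient of $\ell'$ is smaller than $M$.

\begin{lem}[Polygons with sides in sheets]\label{lem:Polygon}
There is a constant $C$ with the following property. Suppose an edge loop in $\widetilde X$ has nonoverlapping subpaths $\gamma_1,\dots,\gamma_k$ that are combinatorial geodesics in distinct sheets, and has $\ell'$ other edges. Then $\sum\abs{\gamma_i}\le\ell'+Ck$.
\end{lem}

\begin{proof}
Closest point projections of peripheral cosets to other peripheral cosets have uniformly bounded diameter \cite{Sisto}. The hyperplanes crossing two convex subcomplexes are those that cross the combinatorial projection of one to the other. So at most $C_0$ hyperplanes cross any two distinct sheets, for some constant $C_0$.

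Fill the loop with a square disc diagram. The dual curves starting on $\gamma_i$ belong to distinct hyperplanes, and none returns to $\gamma_i$. Place the indices $1,\dots,k$ in cyclic order on a circle, and join $i$ to $j$ by a chord if some dual curve joins $\gamma_i$ to $\gamma_j$. Each chord accounts for at most $C_0$ dual curves.

Crossing chords give crossing dual curves, and hence crossing hyperplanes. Since $\dim\widetilde X=n$, no $n+1$ chords cross pairwise. By a theorem of Capoyleas--Pach \cite{CP}, a system of chords on $k$ points with this property has at most $2nk$ members. All the remaining dual curves that start on some $\gamma_i$ end on distinct edges among the other $\ell'$. So we may take $C=4nC_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Consequences}\textup{(\ref{item:Torus})}]
The group $\Gamma$ is torsion-free because $G$ is. Consider an edge loop of length $\ell$ in $E$, parametrized by the boundary of a disc. Call an edge \emph{vertical} if it crosses an edge space. A \emph{pairing} is a system of disjoint bands in the disc that joins the vertical edges in pairs, such that paired edges cross the same edge space in opposite directions. Pairings exist, since the loop projects to a closed path in a tree. Each band has a narrow side and a wide side. Each complementary region belongs to a vertex space, and so has a height. Choose a pairing that minimizes the sum of the heights of the regions.

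We claim that no region is adjacent to the wide sides of two bands in the same edge space. If a region of height $h$ were, we could pair the four vertical edges of these bands in the other way, using two bands inside the region. This splits the region in two and merges two regions of height $h+1$. The sum of the heights would drop by one, a contradiction.

Map each band into its edge space as the product of a combinatorial geodesic with $[0,1]$. Let $w$ be the total length of the narrow sides, so that the wide sides have total length $Mw$. The boundary of each region is now a loop in a vertex space, and its wide sides are geodesics in distinct sheets. Summing Lemma~\ref{lem:Polygon} over the regions gives
\[
 Mw\le w+\ell+C\ell .
\]
Since $M\ge2$, we obtain $w\le(C+1)\ell$. So the bands have total area $O(\ell)$, and the regions have total perimeter $O(\ell)$. By Lemma~\ref{lem:VertexArea}, the original loop has area $O(\ell\log\ell)$. A finitely presented group with a subquadratic Dehn function is word-hyperbolic \cite{BowditchGap}.
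\end{proof}

Theorem~\ref{thm:Main} now follows from Theorems \ref{thm:SelfSimilar} and~\ref{thm:Consequences}, since $G$ embeds in $\Gamma$.

Our construction depends on the dilations of $\R^n$, so it says nothing about the following problem.

\begin{prob}
Suppose a cocompact $\CAT(0)$ cube complex contains a quasi-isometrically embedded product of two trivalent trees. Must a group acting geometrically on it contain $\Z^2$?
\end{prob}

\begin{thebibliography}{99}

\bibitem{BS} V.~Bangert and V.~Schroeder, \emph{Existence of flat tori in analytic manifolds of nonpositive curvature}, Ann. Sci. \'Ecole Norm. Sup. (4) 24 (1991), 605--634.

\bibitem{BW} H.~Bigdely and D.~T. Wise, \emph{Quasiconvexity and relatively hyperbolic groups that split}, Michigan Math. J. 62 (2013), 387--406.

\bibitem{BowditchGap} B.~H. Bowditch, \emph{A short proof that a subquadratic isoperimetric inequality implies a linear one}, Michigan Math. J. 42 (1995), 103--107.

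\bibitem{Bowditch} B.~H. Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. 22 (2012), 1250016.

\bibitem{BH} M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, Berlin, 1999.

\bibitem{CP} V.~Capoyleas and J.~Pach, \emph{A Tur\'an-type theorem on chords of a convex polygon}, J. Combin. Theory Ser. B 56 (1992), 9--15.

\bibitem{CH} P.-E. Caprace and F.~Haglund, \emph{On geometric flats in the $\CAT(0)$ realization of Coxeter groups and Tits buildings}, Canad. J. Math. 61 (2009), 740--761.

\bibitem{Dahmani} F.~Dahmani, \emph{Combination of convergence groups}, Geom. Topol. 7 (2003), 933--963.

\bibitem{DS} C.~Dru\c{t}u and M.~Sapir, \emph{Tree-graded spaces and asymptotic cones of groups}, with an appendix by D.~Osin and M.~Sapir, Topology 44 (2005), 959--1058.

\bibitem{DRS} B.~Durand, A.~Romashchenko and A.~Shen, \emph{Fixed-point tile sets and their applications}, J. Comput. System Sci. 78 (2012), 731--764.

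\bibitem{GMRS} R.~Gitik, M.~Mitra, E.~Rips and M.~Sageev, \emph{Widths of subgroups}, Trans. Amer. Math. Soc. 350 (1998), 321--329.

\bibitem{GS} C.~Goodman-Strauss, \emph{Matching rules and substitution tilings}, Ann. of Math. (2) 147 (1998), 181--223.

\bibitem{Gromov} M.~Gromov, \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, Cambridge Univ. Press, 1993.

\bibitem{HK} G.~C. Hruska and B.~Kleiner, \emph{Hadamard spaces with isolated flats}, Geom. Topol. 9 (2005), 1501--1538.

\bibitem{HW} G.~C. Hruska and D.~T. Wise, \emph{Packing subgroups in relatively hyperbolic groups}, Geom. Topol. 13 (2009), 1945--1988.

\bibitem{IMM} G.~Italiano, B.~Martelli and M.~Migliorini, \emph{Hyperbolic $5$--manifolds that fiber over $S^1$}, Invent. Math. 231 (2023), 1--38.

\bibitem{JS} T.~Januszkiewicz and J.~\'Swi\k{a}tkowski, \emph{Simplicial nonpositive curvature}, Publ. Math. Inst. Hautes \'Etudes Sci. 104 (2006), 1--85.

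\bibitem{Kapovich} I.~Kapovich, \emph{Mapping tori of endomorphisms of free groups}, Comm. Algebra 28 (2000), 2895--2917.

\bibitem{KP} J.~Kari and P.~Papasoglu, \emph{Deterministic aperiodic tile sets}, Geom. Funct. Anal. 9 (1999), 353--369.

\bibitem{Martelli} B.~Martelli, \emph{A $4$--dimensional pseudo-Anosov homeomorphism}, arXiv:2511.10530.

\bibitem{Mozes} S.~Mozes, \emph{Tilings, substitution systems and dynamical systems generated by them}, J. Analyse Math. 53 (1989), 139--186.

\bibitem{Osin} D.~V. Osin, \emph{Elementary subgroups of relatively hyperbolic groups and bounded generation}, Internat. J. Algebra Comput. 16 (2006), 99--118.

\bibitem{Robinson} R.~M. Robinson, \emph{Undecidability and nonperiodicity for tilings of the plane}, Invent. Math. 12 (1971), 177--209.

\bibitem{SW} M.~Sageev and D.~T. Wise, \emph{Periodic flats in $\CAT(0)$ cube complexes}, Algebr. Geom. Topol. 11 (2011), 1793--1820.

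\bibitem{Sisto} A.~Sisto, \emph{Projections and relative hyperbolicity}, Enseign. Math. (2) 59 (2013), 165--181.

\bibitem{Wise} D.~T. Wise, \emph{A flat plane that is not the limit of periodic flat planes}, Algebr. Geom. Topol. 3 (2003), 147--154.

\end{thebibliography}

\end{document}
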